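\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{Harmonic measure on statistically self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K\subset\R^d$, $d\ge2$, be a statistically self-similar set of dimension $s>d-2$, with the strong open set condition and contraction ratios bounded away from $0$ and $1$. We prove that, unless $K$ is deterministic, the harmonic measure of every component of $\R^d\setminus K$ is almost surely carried by a set of packing dimension strictly less than $s$. This solves the dimension drop problem for these random sets, whatever their topology. For strongly separated sets and for fractal percolation, we also prove that harmonic measure is exactly dimensional, with a non-random dimension $\alpha>d-2$, and that it is carried by the one-point components of $K$. In the plane $\alpha<1$, even in the phase where fractal percolation has crossing components.
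\end{abstract}

\maketitle

\section{Introduction}

Statistically self-similar sets are the random counterparts of the attractors of iterated function systems. The first example was Mandelbrot's fractal percolation, and the general theory is due to Falconer \cite{Fa}, Mauldin and Williams \cite{MW}, and Graf \cite{Gr}. Such a set $K\subset\R^d$ satisfies
\begin{equation}\label{ss}
K=\bigcup_{i=1}^Nf_i(K^i),
\end{equation}
where $(f_1,\ldots,f_N)$ is a random family of contracting similarities, with ratios $r_i$, and the $K^i$ are copies of $K$, independent of each other and of this family. Under the open set condition, almost surely on $\{K\neq\emptyset\}$, the Hausdorff dimension of $K$ is the solution $s$ of
\begin{equation}\label{defs}
\E\sum_{i=1}^Nr_i^s=1.
\end{equation}

Suppose that $d\ge2$ and $s>d-2$, so that Brownian motion can hit $K$. The harmonic measure $\omega_z$ is the distribution of the first point of $K$ visited by a Brownian motion started at $z\notin K$. One speaks of \emph{dimension drop} when $\omega_z$ is carried by a set of dimension smaller than that of $K$.

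Some bounds hold for all sets. In the plane, harmonic measure has Hausdorff dimension at most $1$, by the theorems of Makarov \cite{Mak} and of Jones and Wolff \cite{JW}. In $\R^d$ its dimension stays away from $d$ by a theorem of Bourgain \cite{Bo}, but it can exceed $d-1$ \cite{Wo}; see \cite{ABG,P1,P2} for recent work on such universal bounds. Below these thresholds, dimension drop depends on the structure of the set. It was discovered for planar Cantor sets by Carleson \cite{Ca}. It was then proved for many self-similar and self-conformal sets by Makarov and Volberg \cite{MV}, Volberg \cite{Vo}, and Urba\'nski and Zdunik \cite{UZ}, and for classes of non-homogeneous Cantor sets by Batakis \cite{Ba} and by Batakis and Zdunik \cite{BZ}.

For Ahlfors $s$-regular boundaries, Azzam \cite{Az} proved dimension drop when $s>d-1$, and also when $s$ is close enough to $d-1$ and the boundary is uniformly non-flat; see also \cite{CT}. Tolsa \cite{To} proved it for subsets of a hyperplane when $d-3/2\le s<d-1$. However, regularity alone is not enough. David, Jeznach and Julia \cite{DJJ} built Ahlfors regular planar Cantor sets whose harmonic measure is comparable to Hausdorff measure, and such sets exist on a line for every $s<1/2$ \cite{CJT}.

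In the random setting, dimension drop is known for walks \emph{on} trees: Lyons, Pemantle and Peres \cite{LPP1,LPP2} proved it for supercritical Galton--Watson trees, and Curien and Le Gall \cite{CLG} for large critical ones. To our knowledge, the Euclidean problem for the sets \eqref{ss} has remained open, apart from the cases that fall under the deterministic results above. There are two obstacles. First, a set such as fractal percolation has no uniform geometry: it is neither Ahlfors regular nor uniformly perfect, and it may contain large connected components. Second, when the geometry is uniform, some realizations may well have no dimension drop (Example~\ref{exDJJ}).

We prove that \emph{randomness always forces dimension drop} (Theorem~\ref{DROP}). Under the assumptions stated in Section~\ref{sets}, if $K$ is not deterministic, there is $\eta>0$ such that almost surely
$$
\overline{\dim}_P(\omega_z)\le s-\eta\quad\text{for all }z\notin K.
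$$
For strongly separated sets, and for a class of sets built on a grid which includes fractal percolation, we obtain more (Theorem~\ref{EXACT}). Harmonic measure is exactly dimensional, and its dimension $\alpha$ depends neither on the realization nor on the pole. Moreover $\alpha>d-2$, and $\alpha<1$ when $d=2$.

The proof of Theorem~\ref{DROP} compares harmonic measure with the natural Mandelbrot measure $\mu$ on $K$. If there were no dimension drop, the potential of $\mu$ would agree on $K$, locally, with a harmonic function. We resample one piece of $K$ and keep the others. The resulting change of potential is then harmonic across the resampled piece, hence zero, and this forces $K$ to be deterministic.

Several ingredients have earlier sources. The loss in the Cauchy--Schwarz inequality used in Section~\ref{secupper} is Bourgain's device \cite{Bo}, which Azzam \cite{Az} combined with a compactness argument. Rigidity by harmonic continuation is a classical theme for Cantor repellers \cite{Vo,UZ}. The size-biased line of descent comes from \cite{KP}. The regeneration structure in Section~\ref{secren} is modelled on the one for walks on trees \cite{LPP2}, and the use of the critical points of the Green function is due to Carleson \cite{Ca} and to Jones and Wolff \cite{JW}.

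Section~2 fixes the setting, Section~3 states the results and Section~4 discusses examples. Theorem~\ref{DROP} is proved in Sections~5 and~6, and Theorem~\ref{EXACT} in Sections~7 and~8. Two lemmas on $\mu$ are postponed to Section~9.

\section{Preliminaries on harmonic measure and statistically self-similar sets}

\subsection{Dimensions and potentials}

We write $B(x,r)$ for a closed ball and $|E|$ for the diameter of $E$. The lower and upper local dimensions at $x$ of a finite measure $\rho$ on $\R^d$ are the lower and upper limits of $\log\rho(B(x,r))/\log r$ as $r\to0$. The essential supremum of the upper local dimension is denoted $\overline{\dim}_P(\rho)$. It is the least packing dimension of a Borel set of full measure. If both local dimensions equal $\alpha$ at $\rho$-almost every point, then $\rho$ is \emph{exactly dimensional} with dimension $\alpha$.

Let $X$ be a Brownian motion in $\R^d$, started at $z$ under $P_z$. For a compact non-polar set $K$ and $z\notin K$, put
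$$
T=\inf\{t>0:X_t\in K\},\qquad \omega_z(E)=P_z(T<\infty,\ X_T\in E).
$$
Let $\Gamma$ be the logarithmic ($d=2$) or Newtonian ($d\ge3$) kernel, normalized by $-\Delta\Gamma=\delta_0$. ``Quasi everywhere'' (q.e.) means outside a polar set. We use the following classical facts; see \cite{La,PS,ST}.

\begin{itemize}
\item[(P1)] Polar sets have Hausdorff dimension at most $d-2$. The potential $\Gamma*\rho$ of a finite compactly supported measure is finite q.e.
\item[(P2)] (Balayage.) For $z\notin K$ there is a constant $c_z$ such that $\Gamma*\omega_z\le\Gamma(\cdot-z)+c_z$ on $\R^d$, with equality q.e.\ on $K$.
\item[(P3)] (Lower envelope theorem.) If measures $\rho_j$ on a fixed compact set converge weakly to $\rho$, then $\Gamma*\rho\le\liminf_j\Gamma*\rho_j$ everywhere, with equality q.e.
\end{itemize}

\subsection{The random set and its Mandelbrot measure}\label{sets}

Let $\Phi=(f_1,\ldots,f_N)$ be a random finite family of similarities of $\R^d$, possibly empty. Attach an independent copy $\Phi_u=(f_{u,1},\ldots,f_{u,N_u})$ of $\Phi$ to each finite word $u$ of positive integers, and call $e=(\Phi_u)_u$ the \emph{environment}. The tree $\T=\bigcup_n\T_n$ has the empty word as its root, and
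$$
\T_{n+1}=\{ui:\ u\in\T_n,\ 1\le i\le N_u\}.
$$
Starting from the identity at the root, put $f_{ui}=f_u\circ f_{u,i}$, and let $r_u$ be the ratio of $f_u$. Our assumptions throughout the paper are the following.

\begin{itemize}
\item[(A1)] There are constants $0<r_-\le r_+<1$ such that almost surely $r_i\in[r_-,r_+]$ for all $i$.
\item[(A2)] (Strong open set condition.) There is a non-random bounded open set $O$ such that almost surely the $f_i(O)$ are disjoint subsets of $O$, and
$$
K=\bigcap_{n\ge0}\bigcup_{u\in\T_n}f_u(\overline O)
$$
meets $O$ with positive probability.
\item[(A3)] $\E N>1$, and the solution $s$ of \eqref{defs} satisfies $s>d-2$.
\end{itemize}

Comparing volumes gives $N\le r_-^{-d}$. We fix a non-empty compact convex set $D$ such that almost surely $f_i(D)\subset D$ for all $i$, for instance the closed convex hull of $O$. Put $D_u=f_u(D)$. Replacing $\overline O$ by $D$ does not change $K$.

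Conditionally on $\{K\ne\emptyset\}$, the vertices with infinitely many descendants form a construction of the same kind, with the same $K$, $O$ and $s$, and with $N\ge1$. \emph{In all proofs we therefore assume that $N\ge1$ almost surely.}

For a word $u$, let $e^u=(\Phi_{uv})_v$. If $Z$ is a function of the environment, we write $Z^u=Z(e^u)$. In particular $K_u:=f_u(K^u)$ is the piece of $K$ coded by $u$. Let $\partial\T$ be the boundary of the tree, $x_{|n}$ the prefix of length $n$ of $x$, $[u]$ the cylinder of $u$, and $\pi:\partial\T\to K$ the coding map. By (A2),
\begin{equation}\label{osc}
K_v\cap f_u(O)=\emptyset\quad\text{for distinct }u,v\in\T_n.
\end{equation}

The martingale $Y_n=\sum_{u\in\T_n}r_u^s$ converges to a limit $Y$. The \emph{Mandelbrot measure} $m$ on $\partial\T$ and its image $\mu=\pi_*m$ satisfy
\begin{equation}\label{mu}
m([u])=r_u^sY^u,\qquad \mu=\sum_{u\in\T_n}r_u^s\,(f_u)_*\mu^u.
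\end{equation}

The letters $c,C$ denote positive non-random constants, whose values may change from line to line. We write $a\asymp b$ for $C^{-1}b\le a\le Cb$.

\section{Main results for harmonic measure}

\subsection{Dimension drop}

We call $K$ \emph{deterministic} if there is a compact set $K_*$ such that $K=K_*$ almost surely on $\{K\ne\emptyset\}$.

\begin{thm}\label{DROP}
Assume {\rm (A1)--(A3)}, and suppose that $K$ is not deterministic. There is a constant $\eta>0$ such that, almost surely on $\{K\ne\emptyset\}$,
$$
\overline{\dim}_P(\omega_z)\le\dim_HK-\eta\quad\text{for all }z\in\R^d\setminus K.
$$
\end{thm}

\begin{rem}
The hypothesis concerns the set $K$, and not merely the family $\Phi$. A segment in the plane can be generated by random subdivisions, and it has no dimension drop.
\end{rem}

\subsection{Exact dimension}

We consider two classes of constructions.

\begin{itemize}
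\item[(S)] \emph{Strong separation.} The convex set $D$ can be chosen so that, for some constant $\delta_0>0$, almost surely $\dist(f_i(D),f_j(D))\ge\delta_0$ for $i\ne j$.
\item[(G)] \emph{Grids with a sparse pattern.} Here $D=[0,1]^d$, and $\Phi$ consists of the maps $x\mapsto(x+a)/b$, $a\in A$, where $b\ge2$ is an integer and $A$ is a random subset of $\{0,\ldots,b-1\}^d$. We require that with positive probability $A$ is \emph{sparse}, meaning that distinct points of $A+b\Z^d$ are at $\ell^\infty$-distance at least $2$.
\end{itemize}

The empty set and the singletons are sparse, so the requirement in (G) holds as soon as $\PP(N\le1)>0$.

\begin{thm}\label{EXACT}
Assume {\rm (A1)--(A3)}, and either {\rm (S)} or {\rm (G)}. There is a constant $\alpha$ with the following properties.
\begin{enumerate}
\item Almost surely on $\{K\ne\emptyset\}$, for all $z\notin K$, the measure $\omega_z$ is exactly dimensional with dimension $\alpha$, and $\{x\}$ is a connected component of $K$ for $\omega_z$-almost every $x$.
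\item $\alpha>d-2$.
\item If $d=2$, then $\alpha<1$.
\end{enumerate}
\end{thm}

Fractal percolation is the grid construction in which each digit belongs to $A$ with probability $p$, independently of the others. Its dimension is $d+\log_bp$. For $p\le b^{-2}$ it is almost surely empty or polar, so the next statement covers all non-trivial parameters.

\begin{cor}\label{PERC}
Let $K\subset\R^d$ be fractal percolation with $b^{-2}<p<1$. Almost surely on $\{K\neq\emptyset\}$, every $\omega_z$ is exactly dimensional, with a dimension $\alpha=\alpha(d,b,p)$ such that
$$
d-2<\alpha<d+\log_bp,\qquad\text{and}\qquad\alpha<1\ \text{ if }d=2.
$$
The union of the non-trivial connected components of $K$ has harmonic measure zero.
\end{cor}

\section{Remarks and examples}

\begin{ex}[Grid constructions]
Condition (A2) holds for every law of $A\subset\{0,\ldots,b-1\}^d$ with $\E N>1$. To see this, take $O=\prod_jO_j$. Here $O_j=(-1,2)$ if all the digits that can occur have $j$-th coordinate $0$, or all have $j$-th coordinate $b-1$, and $O_j=(0,1)$ otherwise. A word containing every possible digit codes a cube inside $O$.

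Thus Theorem~\ref{DROP} applies to every non-deterministic grid construction with $\E N>b^{d-2}$, including connected random carpets and sponges. Fractal percolation is not deterministic and satisfies (G), so Corollary~\ref{PERC} follows from the two theorems. For $p$ close to $1$ it crosses the cube with positive probability \cite{CCD}, and the corollary holds in that phase too.
\end{ex}

\begin{ex}[Random spacings]\label{exDJJ}
In $\R^2=\mathbb C$, let $\Phi$ consist of the two maps $x\mapsto rx\pm a/2$, where $r\le1/16$ is fixed and $a$ is uniform on $[1,3]$. Condition (S) holds with $D=B(0,2)$. Every realization is Ahlfors regular of dimension $s=\log2/\log(1/r)$, and our theorems give $0<\alpha<s$.

On the other hand, for small $r$, the counterexamples in \cite{DJJ} are obtained by choosing suitable spacings $a_u\in[1,3]$ at the vertices of the same tree. Hence the exceptional event in Theorem~\ref{DROP} can be non-empty, and the theorem cannot follow from a geometric property shared by all realizations.
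\end{ex}

\begin{rem}
The set $K$ may be deterministic in Theorem~\ref{EXACT}. For planar self-similar Cantor sets, the existence of the dimension and the bound $\alpha<1$ go back to \cite{Ca}.
\end{rem}

\section{Proof of Theorem~\ref{DROP}: Rigidity of the Mandelbrot measure}

We need two properties of $\mu$. Their proofs are in Section~\ref{secmom}.

\begin{lem}\label{mom}
We have $\E Y=1$, and there is $t_0>0$ such that $\E\exp(t_0Y)<\infty$ and $\PP(Y\le y)\le Cy^{t_0}$ for all $y>0$. Almost surely, $\mu$ has support $K$ and vanishes on polar sets. If $Y=1$ almost surely, then almost surely $\mu(B(x,r))\asymp r^s$ for $x\in K$ and $0<r\le1$.
\end{lem}

\begin{lem}\label{flat}
There is a non-random affine subspace $L$, equal to $\R^d$ or to a hyperplane, such that almost surely $K\subset L$ and $\mu(M)=0$ for every $C^1$ hypersurface $M$ of $L$.
\end{lem}

\subsection{Admissible measures}

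Call a finite measure $\sigma$ on $\partial\T$ \emph{admissible} (for $e$) if there is a harmonic function $H$ on $O$ such that
\begin{equation}\label{adm}
\Gamma*\pi_*\sigma\le H\ \text{ on }O,\quad\text{with equality $\mu$-almost everywhere on }O.
\end{equation}
The set of admissible pairs $(e,\sigma)$ is a projection of a Borel set of triples $(e,\sigma,H)$. The events and suprema considered below are therefore measurable for the completed probability.

For $u\in\T$, let $\sigma^u$ be the measure on $\partial\T^u$ given by $\sigma^u([v])=\sigma([uv])$.

\begin{lem}\label{admlem}
Almost surely, the following properties hold.
\begin{itemize}
\item[(i)] If $\sigma$ is admissible for $e$, then $\sigma^u$ is admissible for $e^u$, for all $u\in\T$.
\item[(ii)] If $z\notin K$ and $\pi_*\sigma=\omega_z$, then $\sigma^u$ is admissible for $e^u$, for all sufficiently long $u\in\T$.
\item[(iii)] The set of admissible probability measures is weakly closed.
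\end{itemize}
\end{lem}

\begin{proof}
Suppose that \eqref{adm} holds with $f_u(O)$ in place of $O$. By \eqref{osc}, the part of $\sigma$ outside $[u]$ contributes a potential which is harmonic on $f_u(O)$, and we subtract it from both sides. For any measure $\rho$, the function $(\Gamma*(f_u)_*\rho)\circ f_u$ equals $r_u^{2-d}\,\Gamma*\rho$ up to an additive constant. Since $(f_u)_*\mu^u\ll\mu$, it follows that $\sigma^u$ is admissible for $e^u$. This proves (i). It also proves (ii), by (P2) and Lemma~\ref{mom}, because $z\notin f_u(O)$ when $u$ is long.

For (iii), let $\sigma_j\to\sigma$ be admissible probability measures, with functions $H_j$. We construct $H$ separately on each component $O'$ of $O$. If $O'\cap K=\emptyset$, take $H=\Gamma*\pi_*\sigma$. Otherwise $\mu(O')>0$. By (P1) and (P3) there is then a point $x\in O'$ with
$$
\liminf_jH_j(x)=\Gamma*\pi_*\sigma(x)<\infty.
$$
The $H_j$ are uniformly bounded below by \eqref{adm}. By Harnack's principle, a subsequence converges locally uniformly on $O'$ to a harmonic function $H$. Applying (P3) to this subsequence gives \eqref{adm} on $O'$.
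\end{proof}

\subsection{Resampling one piece}

\begin{pro}\label{rigid}
If $m$ is almost surely admissible, then $K$ is deterministic.
\end{pro}

\begin{proof}
By (A2) and Lemma~\ref{flat}, there is a non-random open ball $B_0\subset O$, centered on $L$, which meets $K$ with positive probability.

\medskip
\noindent{\bf Step 1.} \emph{If $\mu'$ is an independent copy of $\mu$, then almost surely $\mu$ and $\mu'$ have the same mass, and $\Gamma*\mu=\Gamma*\mu'$ outside $D$.}

The set $K$ has no isolated point, since $\mu$ has no atom. So there are words $v\ne w$ of the same length $n$ such that the event
$$
\mathcal E=\{v,w\in\T,\ \ D_v\cap D_w=\emptyset,\ \ D_v\cup D_w\subset B_0\}
$$
has positive probability. This event depends only on the $\Phi_u$ with $|u|<n$.

Let $\widetilde e$ be obtained from $e$ by replacing $e^v$ by an independent copy, and let $\widetilde\mu$ be its measure. Since $\widetilde e$ has the same law as $e$, almost surely \eqref{adm} holds for both Mandelbrot measures, with functions $H$ and $\widetilde H$. On $\mathcal E$, the signed measure
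$$
\lambda=\mu-\widetilde\mu=r_v^s\,(f_v)_*(\mu^v-\widetilde\mu^v)
$$
is carried by the compact convex set $Q=D_v\cap L\subset B_0$. If $L=\R^d$, put $h=H-\widetilde H$ on $B_0$. If $L$ is a hyperplane, let $h$ be the even part of $H-\widetilde H$ under the reflection in $L$. In both cases $h$ is harmonic on $B_0$ and equals $H-\widetilde H$ on $B_0\cap L$.

The function $F=\Gamma*\lambda-h$ is harmonic on the connected open set $B_0\setminus Q$. The measure $r_w^s(f_w)_*\mu^w$ is carried by $(B_0\setminus Q)\cap L$, and it is dominated by both $\mu$ and $\widetilde\mu$. So $F$ vanishes almost everywhere for this measure, hence on a set of positive $\mu$-measure.

The zeros of finite order of the real analytic function $F|_L$ lie in the countably many hypersurfaces $\{G=0,\ \nabla G\ne0\}$ of $L$, where $G$ ranges over $F|_L$ and its partial derivatives. By Lemma~\ref{flat}, $F|_L$ must have a zero of infinite order. It thus vanishes on a non-empty open subset of $L$. If $L$ is a hyperplane, then $F$ is even, so its normal derivative vanishes there as well, and the equation $\Delta F=0$ makes all its derivatives vanish there. In both cases $F=0$ on $B_0\setminus Q$.

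Consequently $h$ on $B_0$ and $\Gamma*\lambda$ on $\R^d\setminus Q$ form a single harmonic function on $\R^d$. At infinity it equals
$$
\lambda(\R^d)\,\Gamma(x)+O(|x|^{1-d}).
$$
By Liouville's theorem it is constant. The expansion then shows that it is zero and that $\lambda(\R^d)=0$. After rescaling by $f_v^{-1}$, this is the claim for the pair $(\mu^v,\widetilde\mu^v)$, almost surely on $\mathcal E$. That pair is independent of $\mathcal E$, so the claim follows.

In particular $Y=1$ almost surely, and $\mu(B(x,r))\asymp r^s$ on $K$.

\medskip
\noindent{\bf Step 2.} \emph{We have $s\le d-1$.}

Otherwise, the bound $\mu(B(x,r))\le Cr^s$ makes $\Gamma*\mu$ a $C^1$ function. Take a realization with $K\cap B_0\ne\emptyset$, and put $g=H-\Gamma*\mu$ on $B_0$. This function is $C^1$, non-negative, zero on $K\cap B_0$, and harmonic where it is positive. It is not identically zero, since $\Delta g=\mu$ on $B_0$.

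So some open ball contained in $\{g>0\}$, with closure in $B_0$, has a zero $\zeta$ of $g$ on its boundary. Hopf's lemma gives $\nabla g(\zeta)\ne0$. This is impossible, because $\zeta$ is an interior minimum of $g$.

\medskip
\noindent{\bf Step 3.} \emph{Conclusion.}

Let $K'$ be the support of $\mu'$ and $E=K\cup K'$. We claim that the orthogonal projection of $E$ on some hyperplane has zero $(d-1)$-dimensional measure. This is clear if $s<d-1$ or if $L$ is a hyperplane.

The remaining case is $s=d-1$ and $L=\R^d$. Then $\mathcal H^{d-1}$ restricted to $K$ is comparable to $\mu$, and likewise for $K'$. By Lemma~\ref{flat}, $E$ is a purely unrectifiable set of finite $\mathcal H^{d-1}$-measure. The Besicovitch--Federer theorem \cite[Theorem 18.1]{Mat} says that almost all projections of such a set on hyperplanes are null, which proves the claim.

If $\R^d\setminus E$ had a bounded component, every projection of $E$ would contain the projection of that component, which is open. Hence $\R^d\setminus E$ is connected. By Step 1 and analyticity, $\Gamma*\mu=\Gamma*\mu'$ outside $E$, hence Lebesgue almost everywhere. Taking Laplacians gives $\mu=\mu'$. So two independent copies of $K$ almost surely coincide, and $K$ is deterministic.
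\end{proof}

\section{Proof of Theorem~\ref{DROP}: Upper bound for the local dimension}\label{secupper}

\begin{pro}\label{upper}
Suppose that, with positive probability, $m$ is not admissible. There is $\eta>0$ such that almost surely, for every admissible $\sigma$,
$$
\limsup_{n\to\infty}\frac{\log\sigma([x_{|n}])}{\log r_{x_{|n}}}\le s-\eta\quad\text{for $\sigma$-almost every }x.
$$
\end{pro}

We first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{DROP}]
By Proposition~\ref{rigid}, Proposition~\ref{upper} applies. Almost surely its conclusion holds for all the environments $e^u$. Let $z\notin K$. Since $\pi$ is a continuous surjection between compact metric spaces, there is a measure $\sigma$ with $\pi_*\sigma=\omega_z$. By Lemma~\ref{admlem}(ii), the bound in Proposition~\ref{upper} holds for $\sigma$. Finally,
$$
\omega_z\big(B(\pi(x),|D|\,r_{x_{|n}})\big)\ge\sigma([x_{|n}]),
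$$
and the quotient of two consecutive radii is at least $r_-$. So the upper local dimension of $\omega_z$ is at most $s-\eta$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{upper}]
{\bf Step 1: The loss in the Cauchy--Schwarz inequality.} For $k\ge1$ define
$$
\Lambda_k=Y-\sup_\sigma\Big(\sum_{v\in\T_k}\sqrt{\sigma([v])\,m([v])}\Big)^2\in[0,Y],
$$
where $\sigma$ ranges over the admissible probability measures and $\sup\emptyset=0$. If $\Lambda_k=0$ for all $k$, there are admissible probability measures $\sigma_k$ with
$$
\sum_{v\in\T_k}\Big(\sqrt{\sigma_k([v])}-\sqrt{m([v])/Y}\Big)^2\le1/k.
$$
They converge weakly to $m/Y$, so $m$ is admissible by Lemma~\ref{admlem}(iii). We can therefore fix $k$ and $\epsilon>0$ such that $\PP(\Lambda_k\ge\epsilon)>0$. Put $\ell=k+1$.

Let $\sigma$ be an admissible probability measure. By Lemma~\ref{admlem}(i), for all $u\in\T$ and $j\ge1$,
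\begin{equation}\label{CS}
\sum_{v\in\T_j^u}\sqrt{\sigma([uv])\,m([uv])}\le\sqrt{\sigma([u])\,r_u^s\,(Y^u-\Lambda_j^u)}.
\end{equation}
Take $j=k$, sum over $u\in\T_1$ and apply the Cauchy--Schwarz inequality. Since $Y=\sum_ir_i^sY^i$, we get
\begin{equation}\label{super}
\Lambda_\ell\ge\sum_{i=1}^Nr_i^s\Lambda_k^i.
\end{equation}
For $u\in\T_{n\ell}$ put
$$
\Sigma(u)=\sum_{j=0}^{n-1}\frac{\Lambda_\ell^{u_{|j\ell}}}{Y^{u_{|j\ell}}}.
$$
By \eqref{CS} with $j=\ell$, the inequality $1-t\le\exp(-t)$, and induction on $n$,
\begin{equation}\label{iter}
\sum_{u\in\T_{n\ell}}\sqrt{\sigma([u])\,r_u^s\,Y^u\exp\Sigma(u)}\le\sqrt Y.
\end{equation}

\medskip
\noindent{\bf Step 2: The loss is linear along most lines of descent.} Define a probability measure on pairs $(e,u)$ by
$$
\mathbb Q_n(\cdot)=\E\sum_{u\in\T_{n\ell}}r_u^s\,\mathbf 1_{\{(e,u)\in\,\cdot\,\}}.
$$
For $0\le j<n\ell$, form a block consisting of $\Phi_{u_{|j}}$, the letter $u_{j+1}$, and the environments of the siblings of $u_{|j+1}$. By the branching property, under $\mathbb Q_n$ these blocks are i.i.d.\ with a law that does not depend on $n$, and they are independent of $e^u$, which has law $\PP$. Given the first two entries of a block, the environments of the siblings are independent with law $\PP$.

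Let $\xi_j$ be the sum of $Y^v$ over the siblings $v$ of $u_{|j+1}$. Let $\zeta_j$ be the indicator that one of them satisfies $\Lambda_k^v\ge\epsilon$. Since $\PP(N\ge2)>0$, the mean of $\zeta_j$ is a positive number, which we call $3c_0$. From $Y^{u_{|j}}\le r_+^s(Y^{u_{|j+1}}+\xi_j)$ we obtain
$$
\sum_{j<n\ell}Y^{u_{|j}}\le C\Big(Y^u+\sum_{j<n\ell}\xi_j\Big).
$$
The variables on the right are independent, and they have an exponential moment by Lemma~\ref{mom}. By Chernoff's bound there is $C_0$ such that, outside an event of $\mathbb Q_n$-probability at most $C\exp(-cn)$,
$$
\sum_{j<n}Y^{u_{|j\ell}}\le C_0n\qquad\text{and}\qquad\sum_{j<n}\zeta_{j\ell}\ge2c_0n.
$$
In that case at least $c_0n$ indices $j<n$ satisfy both $\zeta_{j\ell}=1$ and $Y^{u_{|j\ell}}\le C_0/c_0$. By \eqref{super}, it follows that $\Sigma(u)\ge2c_1n$, where $2c_1=c_0^2r_-^s\epsilon/C_0$.

Call $u\in\T_{n\ell}$ \emph{regular} if $\Sigma(u)\ge2c_1n$ and $Y^u\ge\exp(-c_1n)$. Using also the lower tail estimate in Lemma~\ref{mom}, we have shown that
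\begin{equation}\label{irr}
\E\sum_{u\in\T_{n\ell}\text{ not regular}}r_u^s\le C\exp(-cn).
\end{equation}
On the other hand, \eqref{iter} gives
\begin{equation}\label{reg}
\sum_{u\in\T_{n\ell}\text{ regular}}\sqrt{\sigma([u])\,r_u^s}\le\sqrt Y\exp(-c_1n/2).
\end{equation}

\medskip
\noindent{\bf Step 3: Conclusion.} Let $\eta>0$. The cylinders $[u]$ of generation $n\ell$ with $\sigma([u])\le r_u^{s-\eta}$ have total $\sigma$-mass at most
$$
r_-^{-\eta n\ell}\Big(\sum_{u\text{ not regular}}r_u^s+\sum_{u\text{ regular}}\sqrt{\sigma([u])\,r_u^s}\Big).
$$
If $\eta$ is small, \eqref{irr} and \eqref{reg} show that this is summable in $n$, on an event of probability $1$ which does not depend on $\sigma$. The Borel--Cantelli lemma gives the required bound along the multiples of $\ell$. The other values of $n$ follow by monotonicity and (A1).
\end{proof}

\section{Proof of Theorem~\ref{EXACT}: Regeneration and exact dimension}\label{secren}

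The reduction to $N\ge1$ preserves (S) and (G). For (G), note that either nothing is removed from the tree, or singletons get positive probability. In case (G) we fix a non-empty sparse set $A_0$ with $\PP(A=A_0)>0$.

\subsection{Isolated pieces}

Let $\delta=\delta_0/5$ in case (S) and $\delta=1/5$ in case (G). Denote by $D(t)$ the closed $t$-neighborhood of $D$, and put
$$
U=D(\delta),\quad V=\inte D(2\delta),\quad U_u=f_u(U),\quad V_u=f_u(V),\quad F_n=\bigcup_{u\in\T_n}U_u.
$$
We have $U_{ui}\subset f_u(D(r_+\delta))\subset\inte U_u$ and $\overline{V_{ui}}\subset V_u$. The sets $F_n$ decrease to $K$.

Call $u\in\T_n$ \emph{isolated} if $\overline{V_u}\cap\overline{V_v}=\emptyset$ for all other $v\in\T_n$. In case (S) every vertex is isolated. If $u$ is isolated, then $uv$ is isolated in $\T$ exactly when $v$ is isolated in $\T^u$. Moreover $K\cap\overline{V_u}=K_u$, so that
\begin{equation}\label{balls}
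K\cap B(x,\delta r_u)\subset K_u\subset B(x,|D|\,r_u)\quad\text{for }x\in K_u.
\end{equation}

Let $\tau$ be the exit time from $V$. Fix $o\in\partial U$, and put
$$
\nu_z(E)=P_z(T<\tau,\ X_T\in E),\qquad\nu=\frac{\nu_o}{\nu_o(K)},
$$
$$
\kappa=\inf_{z\in D(r_+\delta)}P_z(X\text{ hits }K\text{ before }\partial U).
$$
Since $K$ is not polar, the last probability is a positive superharmonic function of $z\in\inte U$. So $\kappa>0$ almost surely. The strong Markov property gives $\nu_o(K)\ge c\kappa$. Harnack's inequality in the connected set $V\setminus D$ gives $\nu_z\asymp\nu_o$ for $z\in\partial U$.

Let $g\ge0$ be subharmonic near $U_u$ and zero q.e.\ on $K_u$, and let $v$ be an isolated strict descendant of $u$. Start Brownian motion on $\partial U_v$ and stop it on $K_u\cup\partial U_u$. With the maximum principle, this gives
\begin{equation}\label{decay}
\sup_{U_v}g\le(1-\kappa^u)\sup_{U_u}g.
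\end{equation}

We write $G_\Omega$ for the Green function of an open set $\Omega$. It is extended in the usual way to a subharmonic function away from its pole, zero q.e.\ outside $\Omega$.

\begin{lem}\label{local}
Let $u$ be isolated, let $\Omega$ be $\R^d$ or $V$, and let $z\in\Omega\setminus(K\cup U_u)$. Let $\rho=\omega_z$ in the first case and $\rho=\nu_z$ in the second. There is a number $t\in[0,\infty)$ such that
\begin{itemize}
\item[(i)] $\rho(f_u(E))\asymp t\,\nu_o^u(E)$ for all Borel sets $E\subset K^u$;
\item[(ii)] $\sup_{U_u}G_{\Omega\setminus K}(z,\cdot)\asymp t\,r_u^{2-d}$, provided $z\notin\overline{V_u}$.
\end{itemize}
\end{lem}

\begin{proof}
Consider the successive entrances of $X$ into $U_u$, separated by exits from $V_u$, which occur before $X$ hits $K$ or leaves $\Omega$. Let $\varrho$ be the expected counting measure of the entrance points, transported to $\partial U$ by $f_u^{-1}$. Put $t=\varrho(\partial U)$. Since $V_u\subset\Omega$ and $K\cap\overline{V_u}=K_u$, the strong Markov property gives
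$$
\rho(f_u(E))=\int\nu_y^u(E)\,\varrho(dy).
$$
This proves (i) and the finiteness of $t$.

Fix $y'\in\inte U\setminus D$. The Green function is an occupation density, so the same decomposition gives
$$
G_{\Omega\setminus K}(z,f_u(y'))=r_u^{2-d}\int G_{V\setminus K^u}(y,y')\,\varrho(dy).
$$
The integrand lies between $G_{V\setminus D}(y,y')$ and $G_V(y,y')$, so it is comparable to $1$. Now (ii) follows from Harnack's inequality in $V_u\setminus D_u$ and the maximum principle in $U_u$.
\end{proof}

\subsection{Regeneration levels}

We work under $\bP_z=\PP\otimes P_z$, on the event $\{z\notin K\}$. Let $S_n$ be the first time $t\ge0$ at which $X_t\in F_n$, so that $S_n\uparrow T$. Let $\G_n$ be generated by the $\Phi_u$ with $|u|<n$ and by the path up to $S_n$. Together, these $\sigma$-fields determine the environment and the path up to $T$. All the events considered below depend only on these data.

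When $S_n<\infty$, let $u(n)$ be the first word of $\T_n$, in lexicographic order, with $X_{S_n}\in U_{u(n)}$. Put
$$
I_n=\{S_n<\infty,\ u(n)\text{ is isolated},\ X_{S_n}\in\partial U_{u(n)}\}\in\G_n.
$$
On $I_n$, writing $u=u(n)$, define
$$
Z_n=f_u^{-1}(X_{S_n})\in\partial U,\qquad\theta_n(e,X)=\big(e^u,\ (f_u^{-1}(X_{S_n+r_u^2t}))_{t\ge0}\big).
$$
By the branching property, the strong Markov property and Brownian scaling,
\begin{equation}\label{markov}
\text{on $I_n$, the conditional law of $\theta_n$ given $\G_n$ is }\bP_{Z_n}.
\end{equation}
Let $R=\{T<\tau\}$ and $R_n=I_n\cap\theta_n^{-1}(R)$. When $R_n$ occurs, we call $n$ a \emph{regeneration level}. This means that after time $S_n$ the path stays in $V_{u(n)}$ until it hits $K$.

\begin{lem}\label{access}
On the event $\{S_n<\infty,\ X_{S_n}\in\partial F_n\}$,
$$
\bP_z\Big(R_{n+1},\ \sup_{S_n\le t\le T}|X_t-X_{S_n}|\le Cr_+^n\ \Big|\ \G_n\Big)\ge c.
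$$
Consequently, almost surely on $\{z\notin K,\ T<\infty\}$ there are infinitely many regeneration levels.
\end{lem}

\begin{proof}
Let $u=u(n)$ and $B'=B(X_{S_n},2|V|r_u)$. With conditional probability at least $c$, every $w\in\T_{n+1}$ with $U_w\cap B'\ne\emptyset$ is isolated. This is automatic in case (S). In case (G), ask that the boundedly many $v\in\T_n$ for which $V_v$ meets the double of $B'$ all use the pattern $A_0$. The cubes of their children are then at mutual distances at least $b^{-n-1}>4\delta b^{-n-1}$, which suffices.

The set $U_{u1}\subset U_u$ contains a ball of radius $\delta r_-r_u$. Given the families of generation $n$, the path reaches this ball before leaving $B'$ with probability at least $c$. It then meets $F_{n+1}$ for the first time inside $B'$, so $I_{n+1}$ occurs. Finally $\bP_y(R)\asymp\E\nu_o(K)>0$ for $y\in\partial U$, and the inequality follows from \eqref{markov}.

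For the last assertion, fix $j$. On the event in question, the conditional probability of $\bigcup_{i\ge j}R_i$ given $\G_n$ is at least $c$ for all large $n$. By L\'evy's zero--one law, this union occurs almost surely on that event.
\end{proof}

For $y\in\partial U$ let $\bP_y^*=\bP_y(\cdot\,|R)$. Under this law, denote the regeneration levels by $0=n_0<n_1<\cdots$, and put $\theta=\theta_{n_1}$. On $R_n$, the path after $S_n$ only meets the descendants of $u(n)$, so $R_{n+j}$ coincides with $\theta_n^{-1}(R_j)$. Hence $\theta^k=\theta_{n_k}$.

\begin{lem}\label{erg}
There is a probability measure $\varpi$ on $\partial U$ such that $\bP^*=\int\bP_y^*\,\varpi(dy)$ is $\theta$-invariant and ergodic. Every $\theta$-invariant event has the same probability under $\bP^*$ and under each $\bP_y^*$. Moreover $\bar n:=\mathbf E^*n_1<\infty$.
\end{lem}

\begin{proof}
Let $j<n$. On $R_n$, the event $R_j$ coincides with the $\G_n$-measurable event $I_j\cap\{X([S_j,S_n])\subset V_{u(j)}\}$. Indeed, on the latter event $u(n)$ is a descendant of $u(j)$, so that $V_{u(n)}\subset V_{u(j)}$. Thus $R\cap\{n_k=n\}$ is the intersection of $\theta_n^{-1}(R)$ with a $\G_n$-measurable subset of $I_n$.

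Let $\mathcal F_k$ be generated by the events $\mathcal E\cap\{n_k=n\}$, where $n\ge0$ and $\mathcal E\in\G_n$. By the previous paragraph these $\sigma$-fields increase, and $\G_k\subset\mathcal F_k$. By \eqref{markov}, under $\bP_y^*$ the conditional law of $\theta^k$ given $\mathcal F_k$ is $\bP^*_{Z_{n_k}}$.

Put $\Pi(y,E)=\bP_y^*(Z_{n_1}\in E)$, where $n_1=\min\{n\ge1:R_n\text{ occurs}\}$. The function $y\mapsto\bP_y(R,\ Z_{n_1}\in E)$ is harmonic on the connected set $V\setminus D(r_+\delta)$. Harnack's inequality gives $\Pi(y,\cdot)\ge c\,\Pi(o,\cdot)$ for $y\in\partial U$. This is Doeblin's condition. So $\Pi$ has an invariant probability measure $\varpi$, and bounded $\Pi$-harmonic functions are constant. The invariance of $\bP^*$ follows.

If $\mathcal E$ is $\theta$-invariant, then $y\mapsto\bP_y^*(\mathcal E)$ is $\Pi$-harmonic, hence equal to a constant $a$. Thus $\bP_y^*(\mathcal E|\mathcal F_k)=a$ for all $k$, and letting $k\to\infty$ gives $a\in\{0,1\}$.

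Finally, when $Cr_+^n<\delta$, Lemma~\ref{access} gives
$$
\bP_y(R\cap R_{n+1})\ge c\,\bP_y(S_n<\tau)\ge c\,\bP_y(R).
$$
So $\bP^*(R_n)\ge c$ for large $n$. By Birkhoff's theorem, the regeneration levels have almost sure density $1/\bar n$, and bounded convergence gives $1/\bar n\ge c$.
\end{proof}

\subsection{Proof of Theorem~\ref{EXACT}(1)}

Write $v_k=u(n_k)$. By Lemma~\ref{erg} and (A1), there is $\chi\in(0,\infty)$ such that, $\bP^*$-almost surely,
\begin{equation}\label{lln}
n_k/k\to\bar n\qquad\text{and}\qquad-k^{-1}\log r_{v_k}\to\chi.
\end{equation}
The law of $(e,X_T)$ under $\bP^*$ is equivalent to $\PP(de)\,\nu(dx)$, and $X_T\in K_{v_k}$. So $\Psi_k=-\log\nu(K_{v_k})$ is almost surely finite. By Lemma~\ref{local}(i) with $\Omega=V$,
$$
|\Psi_{k+j}-\Psi_k-\Psi_j\circ\theta^k|\le C\qquad(k,j\ge1).
$$
Thus $C-\Psi_k$ is subadditive and bounded above. By Kingman's theorem, $\Psi_k/k$ converges almost surely to a constant $h\in[0,\infty]$. By \eqref{balls} and \eqref{lln}, both local dimensions of $\nu$ at $X_T$ equal
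$$
\alpha:=h/\chi.
$$
This number is finite, since local dimensions in $\R^d$ are at most $d$ almost everywhere. So, almost surely, $\nu$ and all the $\nu^u$ are exactly dimensional with dimension $\alpha$.

Fix a point $z$ with rational coordinates. By Lemma~\ref{access} and Fubini's theorem, almost surely on $\{z\notin K\}$, $\omega_z$-almost every $x$ lies in $K_u$ for infinitely many isolated $u$. These pieces are open and closed in $K$, so $\{x\}$ is a component of $K$. By Lemma~\ref{local}(i), on each small isolated piece $\omega_z$ is comparable to a multiple of $(f_u)_*\nu^u$. Hence $\omega_z$ is exactly dimensional with dimension $\alpha$. Harnack's inequality extends both conclusions to every $z\notin K$. \qed

\subsection{Proof of Theorem~\ref{EXACT}(2)}

Let $M_k=\sup_{U_{v_k}}G_{V\setminus K}(o,\cdot)$. For large $k$ we have $o\notin\overline{V_{v_k}}$. Lemma~\ref{local} and \eqref{decay} then give
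$$
\nu_o(K_{v_k})\le Cr_{v_k}^{d-2}M_k\qquad\text{and}\qquad M_{k+1}\le(1-\kappa\circ\theta^k)M_k.
$$
By Birkhoff's theorem, $h\ge(d-2)\chi+\mathbf E^*\kappa$. Since $\kappa>0$ almost surely, $\alpha>d-2$. \qed

\section{Proof of Theorem~\ref{EXACT}: The planar bound}

Let $d=2$. Start $X$ uniformly on a fixed circle surrounding $\overline V$, and write $E$ for the Brownian expectation in a fixed environment. The laws $\omega$ of $X_T$ and $\omega^{(n)}$ of $X_{S_n}$ are the harmonic measures at infinity of $K$ and $F_n$.

Let $\Omega_n$ be the component of $\widehat{\mathbb C}\setminus F_n$ that contains $\infty$. Let $g_n$ be its Green function with pole at $\infty$, extended by zero, and let $g$ be the corresponding function for $K$. In this section Green functions have logarithmic poles of coefficient $1$. Thus $g_n(z)=\log|z|+\gamma_n+o(1)$ at infinity, and $\Delta g_n=2\pi\omega^{(n)}$. We have $g_n\le g$, and $\gamma_n\ge-C$ because $F_n\subset U$.

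Recall that the Green function of a domain with $q$ complementary components, none of them a point, has $q-1$ critical points, counted with multiplicity (see \cite{GM}). Put
$$
\Theta_n=\sum_{\zeta\in\Omega_n:\ \nabla g_n(\zeta)=0}g_n(\zeta),
$$
with multiplicities.

Choose $\kappa_0>0$ with $\bP^*(\kappa\ge\kappa_0)>0$. Call a vertex $u$ \emph{good} if it is isolated and $\kappa^u\ge\kappa_0$. Call a regeneration level $j$ \emph{good} if $u(j)$ is good. By Birkhoff's theorem, the good levels have density
$$
\beta=\bP^*(\kappa\ge\kappa_0)/\bar n>0.
$$
This property and \eqref{lln} are $\theta$-invariant, so they hold almost surely under every $\bP_y^*$. By \eqref{markov} and Lemma~\ref{access}, they also hold almost surely for the path started on the circle.

The inequality $\alpha<1$ follows from the next two lemmas.

\begin{lem}
Almost surely, $\limsup_n\Theta_n/n\le(1-\alpha)\chi/\bar n$.
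\end{lem}

\begin{proof}
The function
$$
\phi=\log|\nabla g_n|+g_n+\sum_{\nabla g_n(\zeta)=0}G_{\Omega_n}(\cdot,\zeta)
$$
extends harmonically to all of $\Omega_n$, and $\phi(\infty)=\gamma_n+\Theta_n$.

Let $y\in\partial\Omega_n\cap\partial U_u$, with $u\in\T_n$. In both cases (S) and (G), we have $\dist(y,K)\ge\delta r_u$. By Harnack's inequality, $g_n\le g\le Cg(y)$ on $B(y,\delta r_u/2)$. Every point of $\partial F_n$ in this disc lies on the boundary of a disc of radius $\delta r_u/16$ contained in $F_n$. Comparing $g_n$ with a radial harmonic function on an annulus around such a disc gives, for $z\in\Omega_n$ close to $y$,
$$
|\nabla g_n(z)|\le\frac{2g_n(z)}{\dist(z,F_n)}\le\frac{Cg(y)}{r_u}.
$$
The right-hand side is a positive continuous function of $y\in\partial\Omega_n$, and the other terms of $\phi$ vanish on the boundary. By the maximum principle,
\begin{equation}\label{carleson}
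\Theta_n\le C+E\log\frac{g(X_{S_n})}{r_{u(n)}}.
\end{equation}

Let $j$ be the last good level not exceeding $n$, and let $v=u(j)$. Almost surely $j/n\to1$. Since $u(n)$ descends from $v$, both $-n^{-1}\log r_{u(n)}$ and $-n^{-1}\log r_v$ tend to $\chi/\bar n$.

Inside the starting circle, $g$ is the average of the Green functions of $\mathbb C\setminus K$ with poles on that circle. Lemma~\ref{local} and the bound $\nu_o^v(K^v)\ge c\kappa_0$ therefore give
$$
g(X_{S_n})\le\sup_{U_v}g\le C\omega(K_v).
$$
By Theorem~\ref{EXACT}(1) and \eqref{balls}, $\omega(K_v)=r_v^{\alpha+o(1)}$. Hence
$$
\limsup_{n\to\infty}\frac1n\log\frac{g(X_{S_n})}{r_{u(n)}}\le\frac{(1-\alpha)\chi}{\bar n}.
$$
In a fixed environment, the variables on the left are uniformly bounded above, because $g$ is bounded on $U$. We conclude by \eqref{carleson} and Fatou's lemma.
\end{proof}

\begin{lem}
Almost surely, $\liminf_n\Theta_n/n\ge c\beta$.
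\end{lem}

\begin{proof}
Let $q(t)$ be the number of components of $\{g_n\le t\}$. If $t>0$ is not a critical value, then $g_n-t$ is the Green function of $\{g_n>t\}$, so it has $q(t)-1$ critical points there. Therefore
\begin{equation}\label{levels}
\Theta_n=\int_0^\infty(q(t)-1)\,dt.
\end{equation}

Let $\mathcal A$ be the set of good vertices of length less than $n$. For $u\in\mathcal A$ put $a_u=\min_{\partial U_u}g_n$. The function $g_n$ is harmonic on $V_u\setminus f_u(D(r_+\delta))$, so $a_u\asymp\max_{U_u}g_n$. Test $\Delta g_n$ against a smooth function supported in $U_u$, equal to $1$ on $f_u(D(r_+\delta))$, and with Laplacian at most $Cr_u^{-2}$ in absolute value. This gives
\begin{equation}\label{flux}
\omega^{(n)}(U_u)\le Ca_u.
\end{equation}

For $t>0$ let $\mathcal A_t=\{u\in\mathcal A:\ a_u/2<t<a_u\}$. By \eqref{decay}, the quantity $\max_{U_u}g_n$ decreases by a factor at least $1-\kappa_0$ from a good vertex to any good strict descendant. So a line of descent contains at most $C$ elements of $\mathcal A_t$. It follows that $\mathcal A_t$ contains at least $\#\mathcal A_t/C$ vertices none of which descends from another.

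These vertices are isolated, so their sets $U_u$ are disjoint. Each of these sets contains a component of $\{g_n\le t\}$, because $g_n=0$ on $K_u$ and $g_n>t$ on $\partial U_u$. Thus $\#\mathcal A_t\le Cq(t)$.

Moreover $\mathcal A_t$ is empty for $t\ge M:=\sup_Ug$. Integrating over $t\in(0,M)$ and using \eqref{levels} and \eqref{flux}, we obtain
$$
\sum_{u\in\mathcal A}\omega^{(n)}(U_u)\le C\sum_{u\in\mathcal A}a_u\le C(\Theta_n+M).
$$
If $j<n$ is a good level, then $u(j)\in\mathcal A$ and $X_{S_n}\in U_{u(j)}$. So the left-hand side is at least the expected number of good levels below $n$. These levels have density $\beta$, and Fatou's lemma completes the proof.
\end{proof}

\section{Moment estimates and non-flatness}\label{secmom}

\begin{proof}[Proof of Lemma~\ref{mom}]
We have $Y_{n+1}-Y_n=\sum_{u\in\T_n}r_u^s(Y_1^u-1)$. Given the first $n$ generations, the $Y_1^u-1$ are independent, centered and bounded. Also $\sum_{u\in\T_n}r_u^{2s}\le r_+^{sn}Y_n$. Hoeffding's lemma gives
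$$
\E\exp(tY_{n+1})\le\E\exp\big((t+Ct^2r_+^{sn})Y_n\big).
$$
Iterating, we get $\E\exp(tY_n)\le\exp(2t)$ for all $n$, if $t>0$ is small. Hence $Y$ has an exponential moment and $\E Y=1$.

Choose $\vartheta\in(0,1)$ with $\PP(Y\le1/2)\le\vartheta$. Since $N\ge1$ and $\E N>1$, we have $\gamma:=\E\vartheta^{N-1}<1$, and $\E x^N\le\gamma x$ for $0\le x\le\vartheta$. Therefore
$$
\PP(Y\le r_-^{sn}/2)\le\E\vartheta^{\#\T_n}\le\gamma^n.
$$
This gives the lower tail estimate. In particular all the $Y^u$ are positive, so $\mu$ has support $K$.

For $0<r\le1/2$, consider the first vertex $u$ on each line of descent such that $r_u\le r$. The corresponding sets $f_u(O)$ are disjoint, have diameter at most $Cr$, and contain balls of radius $cr$. So at most $C$ of their closures meet $B(x,r)$, and
$$
\mu(B(x,r))\le Cr^s\max\{Y^u:\ u\in\T,\ |u|\le C\log(1/r)\}.
$$
By the exponential moment and the Borel--Cantelli lemma, the maximum is almost surely $O(\log(1/r))$. Thus $\mu$ vanishes on the sets of Hausdorff dimension less than $s$, which include the polar sets by (P1) and (A3).

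If $Y=1$ almost surely, the same inequality gives $\mu(B(x,r))\le Cr^s$. The lower bound holds because, for $x\in K$, the ball contains a piece $K_u$ with $r_u\ge cr$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{flat}]
Let $L$ be the affine hull of $K$, and let $k$ be the largest value that $\dim L$ takes with positive probability. Since $\#\T_n\to\infty$, almost surely some piece $K_u$ has a hull of dimension $k$. So $\dim L=k$ almost surely, and $L=f_i(L^i)$ for all $i\le N$. Given $\Phi$ with $N\ge2$, the subspaces $f_1(L^1)$ and $f_2(L^2)$ are independent and equal, hence constant. Thus $L$ is non-random. Also $k\ge s>d-2$.

Let $J$ be the mean $k$-dimensional volume of a simplex whose $k+1$ vertices are chosen independently according to $\mu/Y$. Since $\mu$ has support $K$, we have $J>0$ almost surely. By Fatou's lemma, for every $\epsilon>0$,
$$
\E\,m\big(\{x:J^{x_{|n}}\to0\}\big)\le\liminf_{n\to\infty}\E\sum_{u\in\T_n}r_u^sY^u\mathbf 1_{\{J^u\le\epsilon\}}=\E\big(Y\mathbf 1_{\{J\le\epsilon\}}\big).
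$$
Letting $\epsilon\to0$ shows that, almost surely, the set $\{x:J^{x_{|n}}\to0\}$ is $m$-null.

Fix such an environment, and let $M$ be a $C^1$ hypersurface of $L$. By martingale convergence, for $m$-almost every $x\in\pi^{-1}(M)$, the proportion of the mass of $[x_{|n}]$ carried by $\pi^{-1}(M)$ tends to $1$. The set $M\cap K_{x_{|n}}$ lies within distance $o(r_{x_{|n}})$ of the tangent space to $M$ at $\pi(x)$. So simplices with vertices in this set have volume $o(r_{x_{|n}}^k)$. After rescaling, $J^{x_{|n}}\to0$ for all these $x$. Hence $\mu(M)=0$.
\end{proof}

\section{Final remarks}

Proposition~\ref{rigid} uses the independence of two different pieces, so Theorem~\ref{DROP} says nothing about deterministic self-similar sets. The constant $\eta$ comes from a compactness argument and is not explicit.

The proof of Theorem~\ref{EXACT} requires isolated pieces, and we do not know whether harmonic measure is exactly dimensional under (A1)--(A3) alone. For fractal percolation we have no formula for $\alpha(d,b,p)$. It would be interesting to know whether it is analytic in $p$ across the connectivity threshold, and whether it can exceed $d-1$ when $d\ge3$.

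\end{document}
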